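\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}

\newcommand{\KT}{\ensuremath{\mathsf{KT}_1}}
\newcommand{\ind}[1]{\mathbf{1}[#1]}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\RR}{\mathbb{R}}

\title{Tight Message Lower Bounds for Deterministic Algorithms with Small IDs: Broadcast and Spanning Tree Construction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the deterministic message complexity of broadcast in the \KT{} CONGEST model, where nodes know the IDs of their neighbors and messages have $O(\log n)$ bits. Awerbuch, Goldreich, Peleg, and Vainish (JACM 1990) proved that $\Omega(m)$ messages are needed on networks with $n$ nodes and $m$ edges, but only for comparison-based algorithms or for a superpolynomial ID space. For general algorithms with $O(\log n)$-bit IDs, the question has remained open.

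Assuming that nodes other than the source are idle until they receive a message, we show that
\[
\Theta\left(m\cdot\frac{\log(n^2/m)}{\log n}\right)
\]
messages are necessary and sufficient when the IDs are $1,\dots,n$. Hence flooding is optimal whenever $m\le n^{2-\varepsilon}$, and dense networks require $\Omega(n^2/\log n)$ messages. The lower bound covers all asynchronous algorithms and all polynomial-time synchronous ones.

We prove the same lower bound for spanning tree construction and leader election in asynchronous networks where all nodes start together, $n$ is known up to a constant factor, and outputs are final. This bound holds even for Las Vegas algorithms. It shows that the $\tilde O(n^{3/2})$-message Monte Carlo algorithm of Mashreghi and King (DISC 2018) has no zero-error counterpart. Our results do not cover synchronous networks in which all nodes start together.
\end{abstract}

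\section{Introduction}\label{sec:intro}

In the \KT{} model~\cite{AGPV}, a network is a connected graph with $n$ nodes and $m$ edges, and each node starts out knowing its own ID and the IDs of its neighbors. In the broadcast problem, one node initiates a computation that has to reach all the others. Flooding does this with $O(m)$ messages. If messages may be arbitrarily long, then $O(n)$ messages suffice, because a depth-first search token can carry the list of visited nodes and never has to try a useless edge. The question is whether knowing one's neighbors still helps when messages are limited to $O(\log n)$ bits, as in the CONGEST model.

Awerbuch, Goldreich, Peleg, and Vainish~\cite{AGPV} set out to prove that it does not. In their words,
\begin{quote}\sl
``Although it seems obvious that the number of messages required for broadcast in this model equals the number of links, no proof of this basic fact has been given before.''
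\end{quote}
They obtained an $\Omega(m)$ lower bound. However, as Mashreghi and King~\cite{MK} point out, it
\begin{quote}\sl
``holds only for (randomized) algorithms where messages may contain a constant number of IDs, and IDs are processed by comparison only and for general deterministic algorithms, where ID's are drawn from a very large size universe.''
\end{quote}
These restrictions matter. By hashing IDs, King, Kutten, and Thorup~\cite{KKT} construct a spanning tree of a synchronous network with $\tilde O(n)$ messages, and Mashreghi and King~\cite{MK} achieve $\tilde O(n^{3/2})$ messages in an asynchronous network. Both algorithms let all nodes start together, and both err with small probability.

This leaves open the case of deterministic algorithms that have IDs of the usual $O(\log n)$ length and may compute with them freely. To our knowledge, the best lower bound for such algorithms was the trivial $\Omega(n)$, unless the running time is severely restricted, and the best upper bound was the $O(m)$ of flooding. We close this gap for broadcast initiated by a single node, and we show that errors are unavoidable in the setting of~\cite{MK}.

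\subsection{Preliminaries: Network Model and Graph Problems}\label{sec:prelim}

Throughout, $n$ is sufficiently large, $2n\le m\le\binom n2$, and logarithms are to base $2$. A \emph{network} is a connected simple graph whose nodes have distinct integer IDs. The \emph{initial knowledge} of a node is its own ID and the set of its neighbors' IDs. An algorithm may depend on $n$ and $m$, and local computation is unrestricted. A message has at most $b$ bits and is addressed to a neighbor by ID, and the recipient learns the sender's ID.

In an \emph{asynchronous} network, a node takes a step when it starts and whenever a message is delivered to it. In a step it may send finitely many messages. An adversary chooses the order of deliveries, but must deliver every message eventually. In a \emph{synchronous} network, every node that is awake takes one step per round and knows the round number. Messages arrive at the end of the round in which they are sent. For our lower bounds we even allow several messages per edge and round.

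We consider two ways of starting a computation.
\begin{itemize}
\item \textbf{Single-source start.} One node, the \emph{source}, starts. Every other node sleeps until it receives a message. This is a special case of adversarial wake-up, the customary assumption for asynchronous networks~\cite{GHS,RTwake}.
\item \textbf{Simultaneous start.} All nodes start at the same time.
\end{itemize}

The only property of \emph{broadcast} that our lower bound uses is that every node other than the source receives a message. In \emph{spanning tree construction}, every node outputs the IDs of its neighbors in a common spanning tree. In \emph{leader election}, every node outputs a bit, and exactly one node outputs $1$. Outputs are final, although a node may keep communicating after it has produced its output.

A \emph{Las Vegas} algorithm may read finitely many private or shared random bits in each step. On every admissible network and under every schedule, with probability $1$, all nodes must produce outputs that form a correct solution.

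\subsection{Our Contributions}\label{sec:contrib}

Our main result needs no restriction on how IDs are used, and it holds for the smallest possible ID space.

\newcommand{\thmMain}{Consider a deterministic algorithm with $b$-bit messages that solves broadcast under single-source start on all networks with ID set $[n]$ and at most $m$ edges. If the algorithm is synchronous and takes at most $T$ rounds, then on one of these networks it sends
\[
\Omega\left(\frac{m\log(n^2/m)}{b+\log n+\log T}\right)
\]
messages. If it is asynchronous, then the same bound holds without the term $\log T$.}

\begin{theorem}\label{thm:main}
\thmMain
\end{theorem}

Under adversarial wake-up, Theorem~\ref{thm:main} applies to every problem in which all nodes have to take part. Examples are wake-up itself, the construction of a spanning tree or minimum spanning tree (MST), and leader election. Some dependence on $T$ is necessary. With $2^{O(n)}$ rounds, a depth-first search can encode its list of visited nodes in the delay between two messages, so $O(n)$ messages suffice.

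In asynchronous networks we do not need sleeping nodes, provided that the size of the network is known only approximately.

\begin{theorem}\label{thm:vegas}
Consider an asynchronous deterministic or Las Vegas algorithm with $b$-bit messages that solves spanning tree construction or leader election under simultaneous start. Suppose that it is correct on all networks that have between $n/3$ and $n$ nodes, IDs from $[n]$, and at most $m$ edges. Then its worst-case expected number of messages is
\[
\Omega\left(\frac{m\log(n^2/m)}{b+\log n}\right).
\]
For spanning tree construction, this holds even if a leader is given.
\end{theorem}

This is the setting of Mashreghi and King~\cite{MK}. Their nodes know the size up to a constant factor, and their leader detects when the tree is complete. They use $O(n^{3/2}\log^{3/2}n)$ messages with high probability, whereas Theorem~\ref{thm:vegas} shows that zero error costs $\Omega(n^2/\log n)$ messages on dense networks. The theorem extends to MST, by letting edge weights be any fixed function of the endpoints' IDs. Hence the $O(m+n\log n)$ messages of Gallager, Humblet, and Spira~\cite{GHS} are optimal among zero-error algorithms for $n\log n\le m\le n^{2-\varepsilon}$.

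The factor $\log(n^2/m)/\log n$ in Theorem~\ref{thm:main} cannot be improved.

\begin{theorem}\label{thm:upper}
There is a deterministic asynchronous algorithm with $O(\log n)$-bit messages that solves broadcast and constructs a spanning tree under single-source start, and sends $O(m\log(n^2/m)/\log n)$ messages on every network with IDs from $[n]$ and at most $m$ edges.
\end{theorem}

Theorems~\ref{thm:main} and~\ref{thm:upper}, together with flooding, give the following.

\begin{corollary}\label{cor:tight}
Consider deterministic broadcast under single-source start in the \KT{} CONGEST model, either asynchronous or synchronous with polynomially many rounds.
\begin{itemize}
\item For the ID space $[n]$, the message complexity is $\Theta(m\log(n^2/m)/\log n)$. Thus $o(m)$ messages are achievable if and only if $m=n^{2-o(1)}$.
\item For every ID space $[n^c]$ and $m\le n^{2-\varepsilon}$, where $c\ge1$ and $\varepsilon>0$ are constants, the message complexity is $\Theta(m)$.
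\end{itemize}
\end{corollary}

Both lower bounds need some nodes to remain unheard, because they are either asleep or delayed. We prove nothing for synchronous networks with simultaneous start, which is the setting of the construction algorithm of~\cite{KKT}. The restricted bounds of~\cite{AGPV} do apply there, and the complexity of general deterministic algorithms in that setting remains open.

\subsection{Technical Challenges and Our Approach}\label{sec:overview}

The argument of~\cite{AGPV} takes one unused edge and redirects both of its ends to new nodes, whose IDs compare in the same way as the old ones. This cannot work against general algorithms. A node can send an $O(k\log n)$-bit checksum of its neighborhood that changes whenever at most $k$ neighbors are replaced. To fool it, we have to replace many neighbors at once. Each of these neighbors then loses an edge, so it too needs many of its neighbors replaced, and so on.

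Our starting point is the recent lower bound of Robinson and Tan~\cite{RT} for one-round graph sketching. They hide a three-way split of the ID space from a node and call the split \emph{safe} if the node's message always distinguishes $A\cup D_0$ from $A\cup D_1$, where $A$, $D_0$, and $D_1$ come from the three parts and $D_0,D_1$ are nonempty. Using the generalized Sauer bound of Karpovsky and Milman~\cite{KM}, they show that short messages leave only an exponentially small fraction of the splits safe. An unsafe split yields a \emph{dangerous} triple, which lets the adversary exchange a whole set of neighbors unnoticed.

We adopt this plan. We hide from the nodes which IDs are in use, bound the number of safe situations by a dimension count over an alphabet of size at least three, and exchange sets of neighbors. However, the graphs of~\cite{RT} have $O(n)$ edges, so flooding them is cheap. Moreover, one endpoint of each exchanged edge lies in a small set of nodes, which can be handled by counting their messages. In a dense network, both endpoints of a removed edge need an exchange of their own, and all these exchanges must agree on which edges are removed. Knowing that each node has some dangerous triple does not give this.

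We obtain the agreement algebraically. Take a graph with $\mu$ edges and give each vertex one of $q\ge3$ candidate IDs. A node's communication history is consistent with some set of possible neighborhoods. We define the \emph{isolation degree} of the node as the least degree of a polynomial that singles out the true neighborhood within this set. A dimension count shows that a short history forces the isolation degree, on average, to be noticeably more than half the number of neighbors. The isolation degrees then sum to more than $\mu$. On the other hand, the requirement that both ends of an edge agree on its removal is expressed by a polynomial of degree one, so all these requirements together have degree at most $\mu$. We show that, because of this gap, the true network cannot be the only solution. Any other solution is a network with additional nodes that the algorithm never contacts.

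\subsection{Additional Related Work}\label{sec:related}

If nodes do not know their neighbors' IDs, then $\Omega(m)$ messages are needed for broadcast and leader election even by Monte Carlo algorithms, as shown by Kutten, Pandurangan, Peleg, Robinson, and Trehan~\cite{KPPRT}. For synchronous \KT{} networks, the result of~\cite{KKT} led to trade-offs between time and messages~\cite{GK,GP,IKM}.

The superlinear \KT{} lower bounds that we know of for small IDs restrict the algorithm. Pai, Pandurangan, Pemmaraju, and Robinson~\cite{PPPR} consider comparison-based algorithms for symmetry breaking. Robinson~\cite{Rob} proves bounds for fast spanner algorithms, and Robinson and Tan~\cite{RTwake} do so for fast wake-up algorithms. In the one-round sketching model, deterministic connectivity needs $\Omega(n^{1/3})$ bits per node~\cite{RT}, and Holm and Lolck~\cite{HL} show that $n/3+O(\log n)$ bits suffice.

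The algebraic tools that we use have well-known precedents. Lemma~\ref{lem:count} follows the linear-algebra proofs of Sauer's lemma~\cite{FP,Smo}. The expansion in Lemma~\ref{lem:safe}, in which every term has low degree in some block of variables, is the device of Croot, Lev, and Pach~\cite{CLP} and of Tao's slice rank formulation~\cite{Tao}. Finding a nonempty subgraph by showing that the empty one cannot be the only solution of a low-degree system goes back to Alon, Friedland, and Kalai~\cite{AFK}.

\subsection{Roadmap}

Section~\ref{sec:isolation} introduces the isolation degree and relates it to entropy. Section~\ref{sec:safe} contains the combinatorial core, which does not refer to any model of computation. Section~\ref{sec:graphs} describes the hard networks. We prove Theorem~\ref{thm:main} in Section~\ref{sec:main}, Theorem~\ref{thm:vegas} in Section~\ref{sec:vegas}, and Theorem~\ref{thm:upper} in Section~\ref{sec:upper}.

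\section{The Isolation Degree}\label{sec:isolation}

Fix integers $q\ge3$ and $d\ge1$. For $k\ge0$, let $\mathcal L_k$ be the real vector space spanned by the functions $[q]^d\to\RR$ that depend on at most $k$ coordinates, and let $\mathcal L_{-1}=\{0\}$. For $k\ge d$, the space $\mathcal L_k$ contains all functions.

\begin{definition}\label{def:isolation}
Let $F\subseteq[q]^d$ and $z\in F$. The \emph{isolation degree} $r_F(z)$ is the least $k\ge0$ for which some $g\in\mathcal L_k$ satisfies $g(z)=1$ and $g(y)=0$ for all $y\in F\setminus\{z\}$.
\end{definition}

We first show that no set has many points of small isolation degree. This takes the place of the Karpovsky--Milman bound in~\cite{RT}.

\begin{lemma}\label{lem:count}
For every $F\subseteq[q]^d$ and $k\ge0$,
\begin{equation}\label{eq:count}
|\{z\in F: r_F(z)\le k\}|\le\sum_{j=0}^{k}\binom dj(q-1)^j.
\end{equation}
Consequently, $\sum_{z\in F}(q-1)^{-r_F(z)}\le2^d$.
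\end{lemma}

\begin{proof}
Since $\ind{y_i=q}=1-\sum_{a<q}\ind{y_i=a}$, the space $\mathcal L_k$ is spanned by the products $\prod_{i\in J}\ind{y_i=a_i}$ with $|J|\le k$ and all $a_i\in[q-1]$. So its dimension is at most the right-hand side of~\eqref{eq:count}. For each $z$ with $r_F(z)\le k$, choose $g_z\in\mathcal L_k$ as in Definition~\ref{def:isolation}. On $F$, these functions are the indicators of distinct points, so they are linearly independent. This proves~\eqref{eq:count}.

Let $\lambda=1/(q-1)<1$. Using the identity $\lambda^j=(1-\lambda)\sum_{k\ge j}\lambda^k$ twice, we get
\begin{align*}
\sum_{z\in F}\lambda^{r_F(z)}
&=(1-\lambda)\sum_{k\ge0}\lambda^k\,|\{z\in F:r_F(z)\le k\}|\\
&\le(1-\lambda)\sum_{k\ge0}\lambda^k\sum_{j=0}^k\binom dj(q-1)^j
=\sum_{j=0}^d\binom dj(q-1)^j\lambda^j=2^d.\qedhere
\end{align*}
\end{proof}

We write $H$ for Shannon entropy.

\begin{lemma}\label{lem:entropy}
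Let $Z$ be uniform on $[q]^d$, and let $A$ be a jointly distributed random variable with finitely many values. Let $F(a)$ be the support of $Z$ conditioned on $A=a$. Then
\[
\log(q-1)\cdot\EE\left[r_{F(A)}(Z)\right]\ge d\log(q/2)-H(A).
\]
\end{lemma}

\begin{proof}
Fix a value $a$, and set $p(z)=2^{-d}(q-1)^{-r_{F(a)}(z)}$ for $z\in F(a)$. These numbers sum to at most $1$ by Lemma~\ref{lem:count}. Gibbs' inequality therefore gives
\[
H(Z\mid A=a)\le\EE\left[\log\frac1{p(Z)}\,\middle|\,A=a\right]
=d+\log(q-1)\cdot\EE\left[r_{F(a)}(Z)\,\middle|\,A=a\right].
\]
Average over $a$, and use $H(Z\mid A)\ge H(Z)-H(A)=d\log q-H(A)$.
\end{proof}

We will use a large isolation degree through the following dual form.

\begin{lemma}\label{lem:dual}
Let $z\in F\subseteq[q]^d$. There is a function $w:F\to\RR$ such that $w(z)=1$ and
\[
\sum_{y\in F}w(y)g(y)=0\qquad\text{for all }g\in\mathcal L_{r_F(z)-1}.
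\]
\end{lemma}

\begin{proof}
The restrictions to $F$ of the functions in $\mathcal L_{r_F(z)-1}$ form a subspace of $\RR^F$. By Definition~\ref{def:isolation}, this subspace does not contain the indicator of $z$. So some linear functional on $\RR^F$ vanishes on the subspace and takes the value $1$ on that indicator. Let $w$ be its vector of coefficients.
\end{proof}

\section{Safe Assignments and Dangerous Switchings}\label{sec:safe}

Let $\Gamma=(V,E)$ be a simple graph without isolated vertices, and let $\Gamma(v)$ denote the set of neighbors of $v$. An \emph{assignment} is a vector $x\in[q]^V$, which we think of as choosing one of $q$ candidate IDs for each vertex. A \emph{view} of $v$ is a vector in $[q]^{\Gamma(v)}$. The \emph{true view} of $v$ under $x$ is the restriction $x|_{\Gamma(v)}$.

For each $v\in V$, let $h_v$ be an arbitrary function on $[q]^V$. Later, $h_v(x)$ will be the communication history of $v$. We let it depend on the entire assignment, which is why the argument can handle any amount of interaction. For a value $a$ of $h_v$, define
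\[
F_v(a)=\left\{x'|_{\Gamma(v)}\ :\ x'\in[q]^V,\ h_v(x')=a\right\}.
\]

\begin{definition}\label{def:switching}
A \emph{switching} of an assignment $x$ is a family $Y=(y^v)_{v\in V}$, where $y^v$ is a view of $v$, such that every edge $\{u,v\}\in E$ is of one of two kinds:
\begin{itemize}
\item it is \emph{kept}, meaning that $y^v_u=x_u$ and $y^u_v=x_v$; or
\item it is \emph{cut}, meaning that $y^v_u\ne x_u$ and $y^u_v\ne x_v$.
\end{itemize}
\end{definition}

\begin{definition}\label{def:safe}
A switching $Y$ of $x$ is \emph{dangerous} if it cuts at least one edge and $y^v\in F_v(h_v(x))$ for every $v\in V$. The assignment $x$ is \emph{safe} if it has no dangerous switching.
\end{definition}

Let $r_v(x)$ be the isolation degree of the true view $x|_{\Gamma(v)}$ in the set $F_v(h_v(x))$.

\begin{lemma}\label{lem:safe}
If $x$ is safe, then $\sum_{v\in V}r_v(x)\le|E|$.
\end{lemma}

\begin{proof}
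Write $F_v=F_v(h_v(x))$, and let $w_v:F_v\to\RR$ be the function that Lemma~\ref{lem:dual} provides for the true view of $v$. For a family of views $Y=(y^v)_{v\in V}$, define
\[
P(Y)=\prod_{\{u,v\}\in E}\Bigl(\ind{y^v_u=x_u}+\ind{y^u_v=x_v}-1\Bigr).
\]
We evaluate the sum
\[
\Phi=\sum_{Y\in\prod_vF_v}P(Y)\prod_{v\in V}w_v(y^v)
\]
in two ways.

The factor of an edge in $P(Y)$ is $1$ if both of its equalities hold, $-1$ if neither holds, and $0$ otherwise. Hence $P(Y)\ne0$ only if $Y$ is a switching of $x$. Since $x$ is safe, the only switching in $\prod_vF_v$ is the one that keeps all edges, and it consists of the true views. For this switching, $P(Y)=1$ and all the values $w_v(y^v)$ are $1$. Thus $\Phi=1$.

Now expand $P$ by choosing one of the three summands for every edge. Each of the resulting terms has the form $\pm\prod_vg_v(y^v)$, where $g_v$ is a product of $j_v\ge0$ indicators of single coordinates. An edge contributes at most one indicator, so $\sum_vj_v\le|E|$. The contribution of this term to $\Phi$ is
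\begin{equation}\label{eq:term}
\pm\prod_{v\in V}\Bigl(\sum_{y\in F_v}w_v(y)g_v(y)\Bigr).
\end{equation}
Suppose that $\sum_vr_v(x)>|E|$. Then each term has a vertex $v$ with $j_v\le r_v(x)-1$. For this vertex, $g_v\in\mathcal L_{r_v(x)-1}$, so its factor in~\eqref{eq:term} is zero by the choice of $w_v$. This gives $\Phi=0$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:core}
Let $X$ be uniform on $[q]^V$. If every assignment is safe, then
\[
\sum_{v\in V}H(h_v(X))\ \ge\ |E|\log\frac{q^2}{4(q-1)}\ \ge\ \frac{|E|\log q}{10}.
\]
\end{lemma}

\begin{proof}
For each $v$, apply Lemma~\ref{lem:entropy} with $Z=X|_{\Gamma(v)}$ and $A=h_v(X)$. The support of $Z$ given $A=a$ is exactly $F_v(a)$. Summing over $v$ and then applying Lemma~\ref{lem:safe}, we obtain
\begin{align*}
\sum_vH(h_v(X))
&\ge2|E|\log(q/2)-\log(q-1)\cdot\EE\Bigl[\sum_vr_v(X)\Bigr]\\
&\ge2|E|\log(q/2)-|E|\log(q-1).
\end{align*}
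This is the first inequality. The second holds for $q=3$ because $\log(9/8)>0.16>(\log3)/10$, and for $q=4$ because $\log(4/3)>0.2$. For $q\ge5$, we have $\log\frac{q^2}{4(q-1)}\ge\log q-2\ge(\log q)/10$.
\end{proof}

The expression $\log\frac{q^2}{4(q-1)}$ vanishes at $q=2$, so the argument needs at least three candidates per vertex.

\section{The Hard Input Graphs}\label{sec:graphs}

Given $n$ and $m$, set
\[
s=\left\lfloor\frac{\sqrt m}{24}\right\rfloor,\qquad
q=\left\lfloor\frac{n}{10s}\right\rfloor,
\]
and let $\Gamma=(V,E)$ be the complete graph on $V=[s]$. We have $qs\le n/10$ and $q\ge\lfloor2.4\,n/\sqrt m\rfloor$. Since $n/\sqrt m>\sqrt2$, it follows that $q\ge3$ and $q\ge n/\sqrt m$. Moreover, $|E|=\Theta(m)$, and therefore
\begin{equation}\label{eq:param}
|E|\log q=\Omega\bigl(m\log(n^2/m)\bigr).
\end{equation}

Our networks use IDs from $[N]$. We take $N=n$, except for leader election, where $N=\lfloor n/2\rfloor$. For $v\in V$ and $a\in[q]$, write $\langle v,a\rangle$ for the ID $(v-1)q+a$. An assignment $x$ splits $[N]$ into three parts:
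\begin{itemize}
\item the \emph{visible nodes} $\langle v,x_v\rangle$, for $v\in V$;
\item the \emph{hidden nodes} $\langle v,a\rangle$, for $v\in V$ and $a\ne x_v$;
\item the \emph{padding nodes} $qs+1,\dots,N$.
\end{itemize}
We define a network $G_x$ for each assignment $x$, and a network $G_{x,Y}$ for each switching $Y$ of $x$ that cuts at least one edge.
\begin{itemize}
\item \textbf{The network $G_x$} consists of the visible nodes and the padding nodes. The visible nodes form a clique, which is a copy of $\Gamma$. The padding nodes are attached as the path $\langle1,x_1\rangle,\,qs+1,\,qs+2,\dots,N$.
\item \textbf{The network $G_{x,Y}$} is obtained from $G_x$ by adding all hidden nodes and joining them in a path. Then, for every cut edge $\{u,v\}$, we replace the edge between $\langle u,x_u\rangle$ and $\langle v,x_v\rangle$ by the two edges
\[
\{\langle v,x_v\rangle,\langle u,y^v_u\rangle\}
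\qquad\text{and}\qquad
\{\langle u,x_u\rangle,\langle v,y^u_v\rangle\}.
\]
Each of these joins a visible node to a hidden node.
\end{itemize}

\begin{lemma}\label{lem:legal}
The graph $G_{x,Y}$ is connected, has ID set $[N]$, and has fewer than $s^2+N\le m$ edges.
\end{lemma}

\begin{proof}
Consider a component of the graph formed by the kept edges of $\Gamma$. It contains an endpoint of a cut edge: if it is all of $V$, because some edge is cut, and otherwise because $\Gamma$ is connected. So every visible node has a path to a hidden node. The hidden nodes form a path, and the padding nodes are attached to a visible node. Hence the graph is connected.

The edges of $\Gamma$ give rise to at most $2|E|<s^2$ edges, and the two paths have fewer than $N$ edges in total. Finally, $s^2\le m/576$ and $N\le n\le m/2$.
\end{proof}

\begin{lemma}\label{lem:knowledge}
Suppose that, for every $v$, the value $h_v(x)$ determines $x_v$, and let $Y$ be a dangerous switching of $x$.
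\begin{enumerate}
\item[(A)] Every padding node has the same initial knowledge in $G_{x,Y}$ as in $G_x$.
\item[(B)] For every $v\in V$, there is an assignment $x'$ such that $h_v(x')=h_v(x)$ and the node $\langle v,x_v\rangle$ has the same initial knowledge in $G_{x,Y}$ as in $G_{x'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
No edge at a padding node is changed, which gives (A). For (B), recall that $y^v\in F_v(h_v(x))$. So there is an $x'$ with $h_v(x')=h_v(x)$ and $x'|_{\Gamma(v)}=y^v$, and in particular $x'_v=x_v$. In both $G_{x,Y}$ and $G_{x'}$, the neighbors of $\langle v,x_v\rangle$ are the nodes $\langle u,y^v_u\rangle$ for $u\in\Gamma(v)$, together with $qs+1$ if $v=1$.
\end{proof}

\section{Completing the Proof of Theorem~\ref{thm:main}}\label{sec:main}

\noindent\textbf{Theorem~\ref{thm:main}} (restated)\textbf{.} {\itshape\thmMain}

\begin{proof}
We begin with a synchronous algorithm. Call a network \emph{admissible} if it has ID set $[n]$ and at most $m$ edges, and let $M$ be the largest number of messages sent on an admissible network. Every node has to be reached, so $M\ge n-1\ge s$. We take $N=n$ and make the padding node $n$ the source.

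\paragraph{The histories.}
We run the algorithm on $G_x$. This network has fewer than $n$ nodes, so the algorithm promises nothing about it. If a node meets a situation in which its behavior is undefined, we let it send nothing. This does not affect executions on admissible networks.

Within a round, we list the steps in order of ID and let each node send its messages one at a time. If an $(M+1)$-st message is sent within the first $T$ rounds, then we \emph{interrupt} the execution immediately after it is sent, and let $\tau(x)$ consist of the current round and the ID of the sender. Otherwise we stop at the end of round $T$ and set $\tau(x)=\bot$.

Let $h_v(x)$ consist of $x_v$, $\tau(x)$, and the ordered list of messages that $\langle v,x_v\rangle$ has sent or received when the execution stops. Each entry of the list gives the round, the direction, the ID of the other endpoint, and the content. An entry can be encoded in $O(b+\log n+\log T)$ bits, and so can the pair $(x_v,\tau(x))$. Each of the at most $M+1$ messages appears in at most two lists. Entropy is at most the expected length of a prefix-free encoding, so for uniform $X$,
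\begin{equation}\label{eq:short}
\sum_{v\in V}H(h_v(X))=O\bigl((M+s)(b+\log n+\log T)\bigr)=O\bigl(M(b+\log n+\log T)\bigr).
\end{equation}

\paragraph{Every assignment is safe.}
Suppose that some $x$ has a dangerous switching $Y$. The network $G_{x,Y}$ is admissible by Lemma~\ref{lem:legal}. We claim that the executions on $G_{x,Y}$ and $G_x$ send exactly the same messages up to the point where the latter is stopped.

We use induction along the order of the steps. Consider the turn of a node in round $t$, and assume that the two executions agree before it.
\begin{itemize}
\item If the node is hidden, then it is asleep, because all earlier messages were addressed to nodes of $G_x$.
\item If it is a padding node, then it has the same initial knowledge in both networks by Lemma~\ref{lem:knowledge}(A), and it has received the same messages. So it acts in the same way.
\item If it is the visible node $\langle v,x_v\rangle$, take $x'$ from Lemma~\ref{lem:knowledge}(B). Since $h_v(x')=h_v(x)$, we have $\tau(x')=\tau(x)$, so the execution on $G_{x'}$ also reaches this turn. Before round $t$, the node has received the same messages in $G_{x,Y}$ as in $G_x$, and hence the same as in $G_{x'}$. Its initial knowledge in $G_{x,Y}$ is that of $G_{x'}$, so it acts as it does in $G_{x'}$. If this turn is not the one named by $\tau(x)$, then both $h_v(x')$ and $h_v(x)$ record all of its messages, and the node sends exactly what it sends in $G_x$. If it is the interrupted turn, then the node begins by sending the messages recorded in $h_v(x')=h_v(x)$, which is all that the claim requires.
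\end{itemize}
This proves the claim.

If $\tau(x)\ne\bot$, then the algorithm sends more than $M$ messages on $G_{x,Y}$, contrary to the definition of $M$. If $\tau(x)=\bot$, then no hidden node of $G_{x,Y}$ has received a message after $T$ rounds, contrary to correctness. So every assignment is safe. Lemma~\ref{lem:core}, \eqref{eq:param}, and~\eqref{eq:short} now give
\[
M(b+\log n+\log T)=\Omega\bigl(m\log(n^2/m)\bigr).
\]

\paragraph{Asynchronous algorithms.}
Suppose that an asynchronous algorithm sends at most $M$ messages on every admissible network. Since $m\log(n^2/m)\le n^2$, we may assume that $M\le n^2$. Run the algorithm in rounds, where in each round a node handles the messages sent to it in the previous round, ordered by sender ID and then by the order of sending. Apart from the first step of the source, nodes act only upon deliveries, so the execution ends with the first round in which nothing is sent. We obtain a synchronous algorithm with at most $M$ messages and $T\le M\le n^2$ rounds. The bound above applies with $\log T=O(\log n)$.
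\end{proof}

\section{Extension to Simultaneous Start and Las Vegas Algorithms}\label{sec:vegas}

We now prove Theorem~\ref{thm:vegas}. The hidden nodes are awake in this setting, but the adversary can delay their messages. Since $G_x$ itself is now a network on which the algorithm has to succeed, the other nodes produce their outputs without waiting for these messages.

Let $M$ be the worst-case expected number of messages of a Las Vegas algorithm, which includes deterministic algorithms as a special case. We associate private random bits with IDs. Fixing all random bits then gives a deterministic algorithm for all networks with IDs from $[n]$.

\paragraph{Spanning tree construction.}
Take $N=n$. If a leader is given, let it be the padding node $n$. Every $G_x$ has at least $9n/10$ nodes and at most $s^2+n\le m$ edges, so the algorithm is correct on it. We run it under the following schedule: all nodes take their initial steps in order of ID, and afterwards the oldest message in transit is always delivered next. We stop after the first step by which all nodes have produced their outputs.

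There are finitely many assignments. So, with probability $1$, this execution stops with a correct output for every $x$. We can therefore fix the random bits so that this holds and the number of messages, averaged over $x$, is at most $M$.

Let $h_v(x)$ consist of $x_v$ and the list of steps taken by $\langle v,x_v\rangle$. For each step, the list gives the delivered message with its sender, the messages sent with their recipients, and the output if there is one. The outputs of the visible nodes contain at most $2s$ IDs in total, because they describe $s-1$ tree edges within the clique and one edge to the padding. Hence
\begin{equation}\label{eq:short2}
\sum_{v\in V}H(h_v(X))=O\bigl(M(b+\log n)+s\log n\bigr).
\end{equation}
Note that $s\log n=o(m)$. Suppose that $M\le c\cdot m\log(n^2/m)/(b+\log n)$ for a sufficiently small constant $c>0$. Then Lemma~\ref{lem:core}, \eqref{eq:param}, and~\eqref{eq:short2} show that some $x$ has a dangerous switching $Y$.

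Let $t$ be the number of deliveries in the execution on $G_x$. On $G_{x,Y}$ we use the same schedule, except that messages sent by hidden nodes are held back until $t$ deliveries have been made or no other message is in transit. This schedule delivers every message eventually.

We claim that, with the fixed random bits, the visible and padding nodes take the same steps as in $G_x$ up to the $t$-th delivery. The induction is as in Section~\ref{sec:main}. If the steps agree so far, then the same messages from these nodes are in transit in the same order, and the same one is delivered next. A padding node responds as in $G_x$ by Lemma~\ref{lem:knowledge}(A). A visible node $\langle v,x_v\rangle$ responds as in the network $G_{x'}$ of Lemma~\ref{lem:knowledge}(B), and hence as in $G_x$, because $h_v(x')=h_v(x)$. The same reasoning applies to the initial steps.

So all visible and padding nodes produce the same outputs as in $G_x$, and none of them names a hidden node as a tree neighbor. These outputs are final, and no spanning tree of $G_{x,Y}$ is consistent with them. The steps involved read only finitely many random bits, so the algorithm errs with positive probability. This is a contradiction, since by Lemma~\ref{lem:legal} the algorithm has to be correct on $G_{x,Y}$.

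\paragraph{Leader election.}
Take $N=\lfloor n/2\rfloor$ and use two copies of the construction, adding $N$ to all IDs in the second. In either copy, $G_x$ has at least $N-n/10\ge n/3$ nodes, so the algorithm is correct on it. Fix the random bits so that the executions on all these networks stop with a correct output, and so that the average numbers of messages for the two copies sum to at most $2M$. Define the histories as before. Then~\eqref{eq:short2} holds for each copy. If $M$ is below the claimed bound, each copy has an assignment with a dangerous switching.

Join the two resulting networks by an edge between two hidden nodes. By Lemma~\ref{lem:legal}, this gives a connected network with $2N$ nodes and at most $2s^2+2N\le m$ edges. The new edge does not change the initial knowledge of any visible or padding node. After the initial steps, we hold back the messages of the hidden nodes, replay the execution of the first copy, and then replay that of the second. Each copy elects a leader, so there are two leaders with positive probability. This contradiction completes the proof of Theorem~\ref{thm:vegas}.\qed

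\section{A Matching Upper Bound}\label{sec:upper}

Finally, we prove Theorem~\ref{thm:upper}. The algorithm is a depth-first search. Its token is too small to carry the list of visited nodes, so nodes of high degree consult a nearby \emph{bookkeeper} instead. Let $\Delta=\lceil\sqrt n\rceil$, let $G(v)$ be the set of neighbors of a node $v$, and let $d_v=|G(v)|$. Only the holder of the token initiates communication, and it waits for all replies before it continues.

The source starts with the token. When a node $v$ holds the token for the first time, it becomes \emph{visited} and computes a list $L_v\subseteq G(v)$. If $d_v\le\Delta$, then $L_v=G(v)$. Otherwise it proceeds as follows.
\begin{enumerate}
\item Node $v$ asks its $\Delta$ smallest neighbors whether they have been \emph{claimed}. If none has, then $v$ claims all of them, becomes a bookkeeper with the set $A_v=\emptyset$, and serves as its own bookkeeper. Otherwise, $v$ picks a claimed neighbor $u$. Its bookkeeper is then the node that claimed $u$, which it reaches in two hops through $u$.
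\item Node $v$ sends $G(v)$ to its bookkeeper $k$, using $\log\binom n{d_v}+O(\log n)$ bits. The bookkeeper returns $L_v=G(v)\setminus A_k$ as a mask of $d_v$ bits and adds $L_v$ to $A_k$. Both strings are split into numbered messages of $O(\log n)$ bits.
\end{enumerate}
Then $v$ sends the token to each node of $L_v$ in turn. A node that is already visited returns it at once. Any other node takes $v$ as its parent, runs the same procedure, and returns the token as a child of $v$ when it has finished.

\begin{lemma}\label{lem:correct}
The algorithm visits every node, and the parent edges form a spanning tree.
\end{lemma}

\begin{proof}
Each node processes at most one list, so the search ends, and at that point every visited node has processed its entire list. Let $u$ be a neighbor of a visited node $v$. Either $u\in L_v$, or $u$ was already in the set of $v$'s bookkeeper, in which case $u\in L_{v'}$ for a node $v'$ visited earlier. In both cases $u$ receives the token. As the network is connected, all nodes are visited. Each node other than the source has a parent that was visited before it, so the parent edges form a spanning tree.
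\end{proof}

\begin{lemma}\label{lem:cost}
The algorithm sends $O(m\log(n^2/m)/\log n)$ messages.
\end{lemma}

\begin{proof}
Bookkeepers claim disjoint sets of $\Delta$ nodes, so there are at most $\sqrt n$ of them. The lists issued by one bookkeeper are disjoint. Hence $\sum_v|L_v|\le n\Delta+n\sqrt n$, and also $\sum_v|L_v|\le2m$. Step~1 costs $O(\min\{d_v,\Delta\})$ messages for node $v$. So Step~1 and the moves of the token use $O(\min\{m,n^{3/2}\})$ messages in total.

For Step~2, let $D=\sum_vd_v\le2m\le n^2$. The function $t\mapsto t\log(en^2/t)$ is increasing for $t\le n^2$, so
\[
\sum_v\log\binom n{d_v}\le\log\binom{n^2}{D}\le D\log\frac{en^2}{D}\le2m\log\frac{en^2}{2m}.
\]
The masks add $D\le 2m$ bits. Since $\log(n^2/m)\ge1$, the total number of messages is
\[
O\left(\min\{m,n^{3/2}\}+\frac{m\log(n^2/m)}{\log n}\right).
\]
If $m\le n^{7/4}$, the second term is at least $m/4$. Otherwise it is at least $n^{7/4}/\log n\ge n^{3/2}$. In both cases it dominates the first term, up to a constant factor.
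\end{proof}

Lemmas~\ref{lem:correct} and~\ref{lem:cost} prove Theorem~\ref{thm:upper}. In a synchronous network, the number of rounds is at most the number of messages, so the algorithm also provides the synchronous upper bound in Corollary~\ref{cor:tight}.

\section{AI Disclosure}

This paper, including its statements and proofs, was written by an AI system. The proofs have not been checked by a human referee or by a proof assistant.

\end{document}
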